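# Complete bipartite subgraphs in point-hyperplane incidence graphs of high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a set of $n$ points and let $\mathcal H$ be a set of $m$ hyperplanes in $\mathbb R^d$ with at least $\gamma mn$ incidences. We prove that some affine subspace contains at least $e^{-K}n$ of the points and lies in at least $e^{-K}m$ of the hyperplanes, where $K=\sqrt d\,(\log d)^{O(1)}/\gamma$. For constant $\gamma$, this proves a conjecture of Singer and Sudan up to a polylogarithmic factor in the exponent. Together with known bounds, it determines the optimal $K$ up to such a factor at every density $\gamma\le 1/2$, and it shows that lattice constructions are nearly extremal throughout.

As a consequence, for $e^{\sqrt d}\le n\le e^{d/10}$, the maximum number of incidences between $n$ points and $n$ hyperplanes in $\mathbb R^d$ with no $K_{2d,2d}$ in the incidence graph is $n^2\sqrt d/\log n$, up to a polylogarithmic factor in $d$.

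## 1 Introduction

We study how large a complete bipartite subgraph is forced in the incidence graph of points and hyperplanes by a given number of incidences. The best known constructions without large complete bipartite subgraphs consist of lattice points, and a basic question is whether anything else can do much better. We answer this question for growing dimension. We begin with the notation and with the earlier results.

### 1.1 Preliminaries

For a set $P$ of $n$ points and a set $\mathcal H$ of $m$ hyperplanes in $\mathbb R^d$, let $\mathrm I(P,\mathcal H)$ be the number of incidences and let $G(P,\mathcal H)$ be the bipartite incidence graph. Let $f(d,\gamma)$ be the least number such that $\mathrm I(P,\mathcal H)\ge\gamma mn$ always forces a complete bipartite subgraph with at least $e^{-f(d,\gamma)}mn$ edges.

We put $L=\ln d$. Implied constants are absolute unless they carry a subscript, and $\tilde O(g)$ stands for $O(g\,(\log_2d)^{O(1)})$.

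The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix. We write $A\preceq B$ if $B-A$ is positive semidefinite. We say that $A\preceq\eta$ *on* a subspace $V$ if $z^\top Az\le\eta\|z\|^2$ for all $z\in V$.

The Kullback–Leibler divergence is denoted by $\mathrm{KL}$. We often use the Gibbs principle
$$\ln \mathbb E_\mu e^{h}=\max_{\mu'}\big(\mathbb E_{\mu'}h-\mathrm{KL}(\mu'\|\mu)\big),\tag{1}$$
where the maximum is attained by the probability measure proportional to $e^h\mu$.

### 1.2 Point-hyperplane incidences

If $G(P,\mathcal H)$ contains no $K_{r,r}$, then
$$\mathrm I(P,\mathcal H)\le O_{d,r}\big((mn)^{1-1/(d+1)}+m+n\big)$$
by the results of Chazelle [8], Brass and Knauer [7], and Apfelbaum and Sharir [1]. Lower bounds come from lattice points that avoid low-dimensional subspaces. They were obtained by Brass and Knauer [7], improved by Balko, Cibulka, and Valtr [2], and sharpened by Sudakov and Tomon [18].

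These estimates are made for fixed $d$. If $m,n\le e^{O(d)}$, then the factor $(mn)^{-1/(d+1)}$ is bounded from below and the upper bound says nothing.

### 1.3 Incidences in high dimension

The dependence on $d$ is closely related to the log-rank conjecture. Lovett [14] proved that a 0-1 matrix of rank $d$ has a constant submatrix of density $e^{-\tilde O(\sqrt d)}$. He conjectured a similar statement for all-zero submatrices of real matrices in which most entries vanish. Singer and Sudan [17] showed that $f(d,\gamma)\le O(d\ln(2/\gamma))$ and extended the question to every constant density.

**Conjecture 1** ([17, Conjecture 1.6]). *For every fixed $\gamma>0$, we have $f(d,\gamma)\le O_\gamma(\sqrt d)$.*

Known examples give $f(d,1/2)\ge\Omega(\sqrt d)$, and $f(d,\gamma)\ge\Omega(d)$ for some $\gamma$ of order $d^{-1/2}$; see [14, 17]. The conjecture is false over $\mathbb F_2$, where the standard inner product vanishes on half of all pairs, but on no product set of density above $2^{-d}$.

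Bounds of the conjectured strength have been published under additional assumptions on the coordinates. Hunter, Milojević, Sudakov, and Tomon [11] proved them for disjointness graphs of set systems and for certain nonnegative matrices. For general configurations, they record only the bound that is exponential in $d$. At the other end of the range, Rao and Yehudayoff [15] showed that the inner product of random elements of two sufficiently large subsets of $\{-1,1\}^d$ vanishes with probability $O(d^{-1/2})$.

## 2 Our results

We prove Conjecture 1 up to a polylogarithmic factor in the exponent. We also find the correct dependence on the density.

### 2.1 Complete bipartite subgraphs

**Theorem 2.** *Let $d\ge2$ and $\gamma\in(0,1]$. If $n$ points and $m$ hyperplanes in $\mathbb R^d$ have at least $\gamma mn$ incidences, then there is an affine subspace that contains at least $e^{-K}n$ of the points and lies in at least $e^{-K}m$ of the hyperplanes, where*
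$$K\le\tilde O(\sqrt d/\gamma).$$

The matching lower bound interpolates between the examples in [1, 14, 17]. Combining the two, we obtain the following.

**Corollary 3.** *For $d\ge5$ and $0<\gamma\le1/2$, we have*
$$\Omega\Big(d\ln\Big(1+\frac1{\gamma\sqrt d}\Big)\Big)\le f(d,\gamma)\le\tilde O\Big(d\ln\Big(1+\frac1{\gamma\sqrt d}\Big)\Big).$$

Table 1 compares the bounds in the range $\gamma\ge d^{-1/2}$.

| $\gamma$ | constant | $d^{-a}$ with $0<a\le1/2$ |
|---|---|---|
| Upper bound from [17] | $O(d)$ | $O(d\ln d)$ |
| Upper bound from Theorem 2 | $\tilde O(d^{1/2})$ | $\tilde O(d^{1/2+a})$ |
| Lower bound | $\Omega(d^{1/2})$ | $\Omega(d^{1/2+a})$ |

*Table 1. Bounds on $f(d,\gamma)$.*

### 2.2 Incidences with no $K_{r,r}$

**Corollary 4.** *If $G(P,\mathcal H)$ contains no $K_{r,r}$ and $r<\min(m,n)$, then*
$$\mathrm I(P,\mathcal H)\le\tilde O\left(\frac{mn\sqrt d}{\ln(\min(m,n)/r)}\right).$$
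*On the other hand, if $d$ is large and $e^{\sqrt d}\le n\le e^{d/10}$, then there are $n$ points and $n$ hyperplanes in $\mathbb R^d$ with no $K_{2d,2d}$ in their incidence graph and with $\Omega(n^2\sqrt d/\ln n)$ incidences.*

### 2.3 Inner products of regular vectors

Our main tool is a Gaussian bound for the characteristic function of an inner product. Let $u$ be a random vector on a finite probability space with measure $\mu$, and put $\Sigma=\mathbb E\,uu^\top$. We call $u$ *$\beta$-regular* if
$$t\operatorname{tr}\big(Q(\mathbb E_{\mu'}uu^\top-\Sigma)\big)\le t^2\operatorname{tr}(Q\Sigma)+\beta\,\mathrm{KL}(\mu'\|\mu)\tag{2}$$
for all probability measures $\mu'$, all $t\in[-1,1]$, and all $0\preceq Q\preceq I$. By (1), this is equivalent to
$$\ln\mathbb E\exp(t\,u^\top Qu/\beta)\le(t+t^2)\operatorname{tr}(Q\Sigma)/\beta.\tag{3}$$
Regularity thus depends only on the law of $uu^\top$, and it is preserved when $\beta$ increases. If $u$ is $\beta$-regular, then $Au$ is $\|A\|^2\beta$-regular.

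**Theorem 5.** *Let $u$ and $w$ be independent random vectors with covariance matrices $\Sigma$ and $\Gamma$, such that $u-\mathbb Eu$ is $\beta$-regular and $w-\mathbb Ew$ is $\beta'$-regular. Suppose that $0<\delta\le1/4$, that $\beta\beta'\le\delta^{20}$, and that numbers $a,b,r>0$ and a matrix $0\preceq B\preceq\Gamma$ satisfy*
$$\max(a,\|\Sigma\|)\le\beta,\qquad\max(b,\|\Gamma\|)\le\beta',\qquad\operatorname{tr}\Sigma\le ar,\qquad\operatorname{tr}\Gamma\le br,$$
$$\|B\|\le b,\qquad\|B^{1/2}\Sigma B^{1/2}\|\le ab.$$
*Then*
$$\big|\mathbb E\,e^{i\langle u,w\rangle}\big|\le\exp\big(-\tfrac12\operatorname{tr}(B\Sigma)+O(\delta abr)\big).$$

For vectors from a lattice and its dual, this is similar in spirit to the reverse Minkowski theorem [16], which we do not use.

We do not optimize the powers of $L$. Throughout the proofs, $d$ is an upper bound on the dimension, and it is assumed to be sufficiently large.

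## 3 Proof of Theorem 5

We first show that every distribution splits into few regular ones. We then prove that long sums of regular vectors are nearly Gaussian, and we apply this to sums of copies of $u$ and $w$. Amplification by sums is familiar from approximate duality [5].

### 3.1 Regular distributions

The next lemma is related to the reweighting argument of Barak, Kothari, and Steurer [3].

**Lemma 6.** *Let $\mu$ be a probability measure on a finite set, let $u$ be a map from this set to $\mathbb R^d$ with $\|u\|^2\le R$, let $\beta>0$, and put $K=8R/\beta$.*

*(i) There is a probability measure $\mu'\le(d+2)^K\mu$ under which $u$ and $u-\mathbb Eu$ are $\beta$-regular and the covariance matrix of $u$ has norm at most $\beta$.*

*(ii) The measure $\mu$ is a convex combination $\sum_cp_c\mu_c$ of $O((d+2)^KL)$ probability measures, called* cells. *One* exceptional *cell has weight at most $d^{-10}$. Every other cell has the three properties from (i) and satisfies $\mu_c\le d^{10}(d+2)^K\mu$.*

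*Proof.* Consider the unit vector $v=(2R)^{-1/2}\big(u,\sqrt R,\sqrt{R-\|u\|^2}\big)$. For a measure $\mu'$, put $\rho'=\mathbb E_{\mu'}vv^\top$. Choose $\mu'$ to minimize
$$F(\mu')=\mathrm{KL}(\mu'\|\mu)-K\operatorname{tr}(\rho'\ln\rho').$$
Then $F(\mu')\le F(\mu)\le K\ln(d+2)$. On the support of $\mu'$, the first-order condition reads
$$\ln(\mu'/\mu)-K\,v^\top(\ln\rho')v=F(\mu').$$
Since $\ln\rho'\preceq0$ on the span of this support, we get $\mu'\le(d+2)^K\mu$. For every $\mu''$ with the same or smaller support, the first-order condition also gives
$$0\le F(\mu'')-F(\mu')=\mathrm{KL}(\mu''\|\mu')-K\operatorname{tr}\big(\rho''(\ln\rho''-\ln\rho')\big).$$

The last trace is the quantum relative entropy, which does not increase under measurements [13]. Measuring in an eigenbasis of $Q$ and using (1), we obtain
$$t\operatorname{tr}(Q\rho'')\le\mathrm{KL}(\mu''\|\mu')/K+\ln\operatorname{tr}(\rho'e^{tQ}).$$
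As $e^{tQ}\preceq I+(t+t^2)Q$, the vector $v$ is $(1/K)$-regular under $\mu'$. Both $u$ and $u-\mathbb Eu$ are images of $v$ under linear maps of norm at most $2\sqrt R$, so they are $\beta$-regular.

Letting $t\to0$ in (3) gives $\operatorname{Var}(v^\top Qv)\le2/K$. For a unit vector $e$, the quantity $\langle e,u\rangle/\sqrt R$ is the difference of two such forms, given by the projections onto $(e,1,0)$ and $(e,-1,0)$. Hence $\operatorname{Var}\langle e,u\rangle\le8R/K=\beta$, which proves (i).

For (ii), we apply (i) repeatedly to the normalized remaining measure, each time removing a $(d+2)^{-K}$ fraction of its mass. We stop when the remaining mass is at most $d^{-10}$. ∎

### 3.2 Sums of regular vectors

Put $\kappa=\delta^{10}$. We write $\mathcal N(A)$ for the centered Gaussian distribution with covariance matrix $A$.

**Lemma 7.** *Let $\xi_1,\dots,\xi_p$ be independent, centered, $\kappa$-regular vectors with a common covariance matrix $\Sigma$, where $\|\Sigma\|\le\kappa$ and $p\operatorname{tr}\Sigma\le D$. Replace their joint law by a law whose divergence from it is at most $X\le D$. Under the new law, put*
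$$S=\sum_i\xi_i,\qquad c_i=\mathbb E[\xi_i\mid\xi_1,\dots,\xi_{i-1}],\qquad c=\sum_ic_i,$$
*and let $N\sim\mathcal N(\delta^2I)$ be independent of the $\xi_i$.*

*(i) For every coupling of $c$ with $g\sim\mathcal N(A)$, where $\|A\|\le1$, we have $\mathbb E\langle g,c\rangle\le X+\|A\|D$.*

*(ii) There is a coupling with $G\sim\mathcal N(p\Sigma+\delta^2I)$ such that $\mathbb E\|S+N-c-G\|^2\le O(\delta^4D)$.*

*Proof.* Let $X_i$ be the divergence of the conditional law of $\xi_i$, given its predecessors, from its original law $\mu_i$. By the chain rule, $\mathbb E\sum_iX_i\le X$.

By (1), we have $\langle g,c_i\rangle\le X_i+\ln\mathbb E_{\mu_i}e^{\langle g,\xi\rangle}$. By Jensen's inequality and (3), the expectation of the last term is at most $\ln\mathbb E_{\mu_i}e^{\xi^\top A\xi/2}\le\operatorname{tr}(A\Sigma)$. Summing over $i$ gives (i).

For (ii), we use Kantorovich duality. It suffices to show that
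$$\mathbb E\varphi_1(S+N-c)-\mathbb E\varphi_2(G)\le O(\delta^4D)$$
for all bounded continuous functions with $\varphi_1(x)-\varphi_2(y)\le\|x-y\|^2/2$. Following Lasry and Lions [12], put
$$\Phi(x)=\sup_z\inf_y\big(\varphi_2(y)+\tfrac12\|z-y\|^2-\|x-z\|^2\big).$$
Taking $z=x$ and $y=x$, respectively, shows that $\varphi_1\le\Phi\le\varphi_2$. The function $\Phi+\|\cdot\|^2$ is convex. The function $\Phi-\|\cdot\|^2$ is concave, being the supremum over $z$ of a function that is jointly concave in $(x,z)$. Thus $\nabla\Phi$ is Lipschitz and $\|\nabla^2\Phi\|\le2$ almost everywhere. It remains to compare the two expectations of $\Phi$. (For this comparison of metrics, see also [6].)

Put $\Psi(x)=\mathbb E\Phi(x+N)$ and $\psi=\operatorname{tr}(\Sigma\nabla^2\Psi)$. Gaussian integration by parts gives $\nabla\psi(x)=\delta^{-2}\,\mathbb E[\nabla^2\Phi(x+N)\Sigma N]$. Therefore
$$\|\nabla\psi\|\le2\delta^{-1}\sqrt{\operatorname{tr}\Sigma^2}\le2\delta^4\sqrt{\operatorname{tr}\Sigma}.\tag{4}$$

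Fix $i$, condition on $\xi_1,\dots,\xi_{i-1}$, and put $\eta=\xi_i-c_i$ and $k=\operatorname{tr}\Sigma+X_i$. By (2), we have $\mathbb E\|\eta\|^2\le\mathbb E\|\xi_i\|^2\le2k$. By (3), every unit vector $e$ satisfies $\mathbb E_{\mu_i}e^{\langle e,\xi\rangle^2/\kappa}\le\exp(2)$. So the centered law $\mu_i$ is subgaussian with variance parameter $O(\kappa)$, and (1) gives $\|c_i\|^2\le O(\kappa k)$.

For fixed $x$ and $s\in[0,1]$, the matrix $H=\nabla^2\Phi(x+s\eta+N)$ is a function of $s\xi_i+N$. The mutual information between this vector and $\xi_i$ is at most $k/\delta^2$. Hence the law of $\xi_i$ given $s\xi_i+N$ has expected divergence at most $2k/\delta^2$ from $\mu_i$. We apply (2) to this law, with $t=\pm\delta^4$ and with the positive and negative parts of $H/2$ as $Q$. This yields
$$\mathbb E\,\xi_i^\top H\xi_i=\mathbb E\operatorname{tr}(\Sigma H)+O(\delta^4k).$$
Replacing $\xi_i$ by $\eta$ changes the left side by $O(\sqrt\kappa\,k)$. By (4), the right side equals $\psi(x)+O(\delta^4k)$. Since $\mathbb E\eta=0$, Taylor's formula now gives
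$$\mathbb E\Psi(x+\eta)=\Psi(x)+\psi(x)/2+O(\delta^4k).$$

By the heat equation and (4), the same formula holds with a vector from $\mathcal N(\Sigma)$ in place of $\eta$. We replace the increments $\xi_i-c_i$ by independent Gaussian vectors one at a time, starting with the last one. The total error is $O(\delta^4(p\operatorname{tr}\Sigma+X))=O(\delta^4D)$. ∎

### 3.3 The characteristic function

Multiplying $u$ and $w$ by reciprocal scalars, we may assume that $\beta,\beta'\le\kappa$. Put $\ell=-\ln|\mathbb Ee^{i\langle u,w\rangle}|$. Since $\operatorname{tr}(B\Sigma)\le abr$, we may assume that $\ell\le abr$.

Choose even integers $p\in[\delta/a,2\delta/a]$ and $q\in[\delta/b,2\delta/b]$, and put $D=2\delta r$. With independent copies of $u$ and $w$, let
$$S=\sum_{j=1}^p(-1)^ju_j,\qquad S'=\sum_{j=1}^q(-1)^jw_j.$$
The means cancel, so Lemma 7 applies to both sums. Put $A=qB$ and $\|z\|_A^2=z^\top Az$. We estimate
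$$\mathcal E=-\ln\mathbb E\exp(-\|S\|_A^2/2)$$
from both sides.

**The lower bound.** We have $\|A\|\le2\delta$, $\operatorname{tr}A\le D$, and $\|pA\Sigma A\|\le8\delta^3$. Jensen's inequality gives $\mathcal E\le D$. By (1), we have $\mathcal E=X+\frac12\mathbb E\|S\|_A^2$ under a new law of the summands, where $X\le D$ is the divergence of this law.

Take $c$ and $G$ from Lemma 7. The covariance matrix of $-AG$ has norm at most $12\delta^3$, so part (i) gives
$$X+\tfrac12\mathbb E\|G+c\|_A^2\ge X+\tfrac12\mathbb E\|G\|_A^2+\mathbb E\langle AG,c\rangle\ge\tfrac p2\operatorname{tr}(A\Sigma)-12\delta^3D.$$
By part (ii),
$$\mathbb E\|G+c\|_A^2\le(1+\delta^2)\,\mathbb E\|S+N\|_A^2+O(\delta^3D).$$
Finally, $\mathbb E\|S+N\|_A^2\le\mathbb E\|S\|_A^2+\delta^2D$. Altogether,
$$\mathcal E\ge\tfrac{pq}2\operatorname{tr}(B\Sigma)-O(\delta^2D).\tag{5}$$

**The upper bound.** Let $N,N'\sim\mathcal N(\delta^2I)$ be independent, and define
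$$h(y)=|\mathbb Ee^{i\langle u,y\rangle}|,\qquad h_1(y)=\mathbb Eh(y+N'),\qquad h_p(y)=\mathbb Eh(y+N')^p.$$
Put $\chi(u)=|\mathbb E_we^{i\langle u,w\rangle}|^q$. Then $\mathbb E\chi\ge e^{-q\ell}$ and
$$\mathbb Eh_1(S'+N)\ge\mathbb E\,e^{i\langle u,S'\rangle+i\langle u-\mathbb Eu,\,N+N'\rangle}=\mathbb E\big[\chi(u)e^{-\delta^2\|u-\mathbb Eu\|^2}\big].$$
Reweighting the law of $u$ by $\chi\le1$ produces a law of divergence at most $q\ell\le ar$. By (2), the mean of $\|u-\mathbb Eu\|^2$ under this law is at most $3ar$. Jensen's inequality thus gives $\mathbb Eh_1(S'+N)\ge e^{-x}$, where
$$x=q\ell+3\delta^2ar\le ar\le\delta^9D.$$

We now reweight the joint law of $w_1,\dots,w_q,N$ by $h_1(S'+N)$. The new law has divergence at most $x$ and satisfies $\mathbb E\ln h_1(S'+N)\ge-x$.

Talagrand's inequality [19] says that a law with divergence $X$ from $\mathcal N(\delta^2I)$ can be coupled with $\mathcal N(\delta^2I)$ at mean squared distance at most $2\delta^2X$. We apply it to $N$, conditionally on the $w_j$, and then apply Lemma 7 to $S'$. We obtain $c$ and $G\sim\mathcal N(q\Gamma+\delta^2I)$ with
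$$\mathbb E\|S'+N-c-G\|^2\le O(\delta^4D).$$

Next, we replace $c$ by a vector that carries little information. Let $g\sim\mathcal N(I)$ be independent of everything else. Put $\hat c_t=\mathbb E[c\mid\sqrt t\,c+g]$ and $e(t)=\mathbb E\|c-\hat c_t\|^2$. Gaussian integration by parts gives $\sqrt t\,e(t)=\mathbb E\langle g,\hat c_t\rangle$. This equals $\mathbb E\langle g,c'\rangle$, where $c'$ is sampled from the law of $c$ given $\sqrt t\,c+g$. Since $c'$ has the same law as $c$, Lemma 7(i) applied to $\delta^4g$ yields $\sqrt t\,e(t)\le2\delta^4D$.

The mutual information between $c$ and $c+g$ equals $\frac12\int_0^1e(t)\,dt$; see [10]. Hence $\hat c=\hat c_1$ has mutual information at most $2\delta^4D$ with $G$, and
$$\mathbb E\|S'+N-\hat c-G\|^2\le O(\delta^4D).$$

Hölder's inequality, applied to the likelihood ratio of two shifted Gaussians, gives Wang's inequality [21]
$$h_1(y)^p\le h_p(y')\exp(\|y-y'\|^2/\delta^2).$$
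Consequently, $\mathbb E\ln h_p(G+\hat c)\ge-px-O(\delta^2D)$.

On the other hand, $h^p$ is the characteristic function of $S$. So every fixed vector $z$ satisfies
$$\mathbb Eh_p(G+z)\le\mathbb E\exp(-qS^\top\Gamma S/2)\le e^{-\mathcal E}.$$
Applying (1) conditionally on $\hat c$, we get $\mathbb E\ln h_p(G+\hat c)\le-\mathcal E+2\delta^4D$. Therefore
$$\mathcal E\le px+O(\delta^2D)\le pq\,\ell+O(\delta^2D).$$
We combine this with (5) and divide by $pq$. Since $\delta^2D/(pq)\le2\delta abr$, Theorem 5 follows. ∎

## 4 Proof of Theorem 2

Using homogeneous coordinates and renaming the dimension, we work with probability measures $\mu$ and $\nu$ on finite families $X$ and $Y$ of vectors in $\mathbb R^d$, where the vectors in $X$ are nonzero. We put
$$z(\mu,\nu)=\Pr[\langle x,y\rangle=0],$$
and we look for orthogonal subfamilies of large measure. The following version of the bound from [17] settles the cases where $d$ is bounded or $z(\mu,\nu)\le d^{-1/2}$.

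**Lemma 8.** *There is a subspace $V$ with $\mu(V)\nu(V^\perp)\ge z(\mu,\nu)^{d+1}/(d+1)$.*

*Proof.* A random $y$ is orthogonal to independent random vectors $x_1,\dots,x_{d+1}$ with probability at least $z(\mu,\nu)^{d+1}$. One of the $x_i$ lies in the span of the others. By symmetry, we may require this of $x_{d+1}$ at the cost of a factor $d+1$. Let $V$ be the span of the best choice of $x_1,\dots,x_d$. ∎

The remaining proof has several steps, so we first describe its structure.

If the inner products are bounded, then Theorem 5 allows us to split $\mu\times\nu$ into few product measures, almost all of which have either few zeros or only small inner products (Lemma 9). The difficulty is that the nonzero inner products may lie on very many different scales, and we cannot pay for each scale separately.

To remove all large scales at once, we consider the sets $T_y=\{x:|\langle x,y\rangle|>1\}$. We show that the linear forms that are concentrated on $T_y$ are essentially confined to a subspace of dimension $\tilde O(\sqrt d)$, which is the same for many $y$ (Lemma 12). Then $T_y$ is essentially determined by $\tilde O(\sqrt d)$ elements of its complement (Lemma 13), and the pigeonhole principle yields a large product set with bounded inner products (Corollary 14). Finally, we apply these results to a pair of measures whose density of zeros cannot be increased cheaply.

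Throughout, $\theta=L^{-20}$. We use the following form of the matrix Chernoff bound [20]. Let $M_1,\dots,M_n$ be independent copies of a random matrix $M$ of order at most $N$, where $N\ge2$ and $0\preceq M\preceq RI$. If $n\ge C\lceil R/t\rceil\ln N$ for a suitable constant $C$, then their average $\bar M$ satisfies
$$\mathbb EM\preceq2\bar M+tI\qquad\text{and}\qquad\bar M\preceq2\,\mathbb EM+tI\tag{6}$$
with probability at least $0.95$. This is the usual bound applied to $(\mathbb EM+tI)^{-1/2}(M+tI)(\mathbb EM+tI)^{-1/2}$.

### 4.1 Proof for bounded inner products

**Lemma 9.** *Let $\gamma\in(0,1]$, and suppose that $Z=\langle x,y\rangle$ satisfies $|Z|\le e^{L^3}$ on $X\times Y$. Then $\mu\times\nu$ is a convex combination of at most $\exp(\tilde O(\sqrt d/\gamma))$ product measures such that, apart from terms of total weight at most $L^{-21}$, each term satisfies $\Pr[Z=0]<\gamma$ or has $|Z|<1$ on its support.*

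*Proof.* Say that a product measure has *size $R$* if on its support we can write $Z=\langle u(x),w(y)\rangle$ with $u,w\in\mathbb R^d$ and $\|u\|^2,\|w\|^2\le R$. Expanding the vectors $x$ in a basis of maximum volume chosen from $X$ shows that $\mu\times\nu$ has size $de^{L^3}$. We describe a round that halves the size.

Put $\varepsilon=L^{-25}$ and $K=\sqrt d\,L^C/\gamma$, where $C$ is a large constant. Given a product measure of size $R$, apply Lemma 6(ii) to both factors with $\beta=R/K$. Consider a product of two nonexceptional cells with $\Pr[Z=0]\ge\gamma$. Let $\Sigma$ and $\Gamma$ be the two covariance matrices, and let $\lambda_1\ge\dots\ge\lambda_d$ be the singular values of $\Sigma^{1/2}\Gamma^{1/2}$. Then $\lambda_1\le\beta$ and $\sum_j\lambda_j\le R$. We claim that
$$\sum_j\lambda_j\le\varepsilon R.\tag{7}$$

Otherwise, some $r$ satisfies $r\lambda_r\ge\varepsilon R/(2L)$. Put $h=4R/r$ and $\varepsilon'=\varepsilon/(8L)$, so that $\varepsilon'h\le\lambda_r\le\beta$. At most $r/4$ eigenvalues of $\Gamma$ exceed $h$, and at most $r/4$ of the $\lambda_j$ exceed $h$. Intersecting the corresponding spectral subspaces, we find an orthogonal projection $\Pi$ of rank at least $r/2$ with
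$$\Pi\Gamma\Pi\preceq h\Pi,\qquad\lambda_r^2\,\Pi\preceq\Pi\Gamma^{1/2}\Sigma\Gamma^{1/2}\Pi\preceq h^2\Pi.$$

Let $\delta$ be a sufficiently small constant multiple of $\varepsilon'^2$, and put $t_0=\delta^{10}\varepsilon'/\beta$. For $0<|t|\le t_0$, we apply Theorem 5 to $u$ and $tw$, with regularity parameters $\beta/\varepsilon'$ and $t^2\beta/\varepsilon'$, and with
$$a=h,\qquad b=t^2h,\qquad B=t^2\,\Gamma^{1/2}\Pi\Gamma^{1/2}.$$
We obtain
$$|\mathbb Ee^{itZ}|\le\exp(-t^2\varepsilon'^2h^2r/8)\le\exp(-t^2\varepsilon'^2R^2/d).$$
The Fejér kernel is nonnegative, and hence
$$\gamma\le\frac1{t_0}\int_{-t_0}^{t_0}\Big(1-\frac{|t|}{t_0}\Big)\mathbb Ee^{itZ}\,dt\le O\Big(\frac{\sqrt d}{\delta^{10}\varepsilon'^2K}\Big).$$
This is false if $C$ is large, which proves (7).

View $Z$ as the kernel of an operator between the $L^2$ spaces of the two cells. It is the sum of the four kernels
$$\langle u-\mathbb Eu,w-\mathbb Ew\rangle,\qquad\langle u-\mathbb Eu,\mathbb Ew\rangle,\qquad\langle\mathbb Eu,w-\mathbb Ew\rangle,\qquad\mathbb EZ.$$
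The first has trace norm at most $\varepsilon R$ by (7). The next two have trace norm at most $\sqrt{\beta R}\le\varepsilon R$. Since $\operatorname{Var}Z\le3\beta R$ and $\Pr[Z=0]\ge\gamma$, Chebyshev's inequality gives $|\mathbb EZ|\le\sqrt{3\beta R/\gamma}\le\varepsilon R$.

The singular value decomposition therefore gives a new factorization of $Z$ with $\mathbb E\|u\|^2=\mathbb E\|w\|^2\le4\varepsilon R$. We split each factor according to whether the squared norm exceeds $R/2$. Apart from weight $16\varepsilon$, we are left with a product measure of size $R/2$.

We stop splitting a term once it has $\Pr[Z=0]<\gamma$ or has been set aside. After $O(L^3)$ rounds, all other terms have size less than $1$. The weight set aside is $O(L^3\varepsilon)$, and each round multiplies the number of terms by $e^{O(KL)}$. ∎

### 4.2 Sets of small measure

The next two lemmas concern a $\beta$-regular vector $u$ on a finite probability space with measure $\mu$, where
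$$\beta\ge1,\qquad\mathbb Euu^\top\preceq I,\qquad\|u\|\le d.$$
For an event $T$, we write $C(T)=\mathbb E[uu^\top\mathbf 1_T]$.

**Lemma 10.** *Let $w_y$, $y\in Y$, be vectors with $\|w_y\|^2\le\tau\le L^{-13}$. Then there is a vector $v$ with $\|v\|^2\le\tau$ such that*
$$\mu\big(|\langle u,w_y-v\rangle|\ge1\big)\le L^{-7}\tau$$
*for all $y$ in a set of $\nu$-measure at least $\frac12\exp(-\tilde O(\beta\tau))$.*

*Proof.* Put $\delta=L^{-13}$ and $\beta'=\delta^{20}/\beta$. By Lemma 6(i), the vector $w=w_y$ is $\beta'$-regular under some measure $\nu'\le\exp(\tilde O(\beta\tau))\,\nu$. Let $\Gamma=\mathbb E_{\nu'}ww^\top$, and let $\Pi_0$ be the projection onto its eigenvectors with eigenvalues above $\beta'$. The rank of $\Pi_0$ is at most $\tau/\beta'$.

Divide the remaining eigenvalues that exceed $\tau/d^2$ into $O(L)$ intervals $(b/2,b]$ with $b\le\beta'$. Let $\Pi$ be the projection for one such interval, let $r$ be its rank, and put $Z=\langle u,\Pi w\rangle$. Note that $br\le2\tau$ and $\mathbb EZ^2\le\tau$.

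We apply Theorem 5 to $\Pi u$ and $\Pi w$, multiplied by independent random signs, with $a=1$ and $B=\Pi\Gamma$. This gives
$$\mathbb E\cos Z\le1-\tfrac12\mathbb EZ^2+O(\delta\tau).$$
Since $\cos s-1+s^2/2\ge\Omega(\min(s^4,1))$, it follows that $\Pr[|Z|\ge s]\le O(\delta\tau/s^4)$ for $s\le1$.

We take $s$ to be a small multiple of $1/L$ and sum over the intervals. The eigenvalues that are at most $\tau/d^2$ are handled by Chebyshev's inequality. We get
$$\Pr\big[|\langle u,w-\Pi_0w\rangle|\ge1/2\big]\le O(L^{-8}\tau).$$
By Markov's inequality, this bound holds conditionally on $y$ for a set of $\nu'$-measure at least $1/2$.

Finally, round $\Pi_0w_y$ to a $(\sqrt\tau/d)$-net of the ball of radius $\sqrt\tau$ in the range of $\Pi_0$. There is such a net with at most $(3d)^{\tau/\beta'}$ elements, and we let $v$ be the most popular one. The rounding error is again handled by Chebyshev's inequality. ∎

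**Lemma 11.** *Let $T_y$, $y\in Y$, be events with $\mu(T_y)\le\tau\le\theta$. Then there is a subspace $V$ of dimension $\tilde O(\beta\tau)$ such that $C(T_y)\preceq L^{-4}$ on $V^\perp$ for all $y$ in a set of $\nu$-measure at least $\exp(-\tilde O(\beta\tau))$. If $\beta\tau\le L^{-7}$, then $V=\{0\}$ works for all $y$.*

*Proof.* We first show that if $\mu(R)\le L^{-6}$, then
$$C(R)\text{ has at most }6L^6\beta\mu(R)\text{ eigenvalues above }L^{-5}.\tag{8}$$
If $\mu(R)\le d^{-3}$, then $\|C(R)\|\le1/d$. Otherwise, let $Q$ be the projection onto the corresponding eigenvectors and let $k$ be its rank. Applying (2) with $t=1$ and $\mu'=\mu(\cdot\mid R)$ gives $L^{-5}k\le\mu(R)(2k+3\beta L)$. This proves (8) and the last assertion of the lemma. From now on we assume that $\beta\tau>L^{-7}$.

Starting with $T^0_y=T_y$, we construct events $T^i_y$ of measure at most $\tau_i=0.9^i\tau$, passing to a subset of $Y$ at every step. Given $T^i_y$, let $Q\succeq0$ minimize
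$$L^{-6}\operatorname{tr}Q+\mathbb E\big[\mathbf 1_{T^i_y}\,e^{-u^\top Qu}\big].$$
Comparison with $Q=0$ gives $\operatorname{tr}Q\le L^6\tau_i$. The first-order condition gives $\mathbb E[uu^\top\mathbf 1_{T^i_y}e^{-u^\top Qu}]\preceq L^{-6}I$. Thus the part of $T^i_y$ on which $u^\top Qu\le1$ contributes at most $3L^{-6}I$ to $C(T_y)$. Let $T'$ be the other part.

Put $w=4Q^{1/2}\epsilon$, where $\epsilon$ has independent random signs as its coordinates in an eigenbasis of $Q$. Then $\|w\|^2\le16L^6\tau_i$. By the Paley–Zygmund inequality, every point of $T'$ satisfies $|\langle u,w\rangle|\ge2$ with probability at least $3/16$. So for some value $w_y$ of $w$, the part of $T'$ with $|\langle u,w_y\rangle|<2$ has measure at most $\frac{13}{16}\tau_i$.

Apply Lemma 10 to these vectors, keep only the resulting set of $y$, and put $R_i=\{|\langle u,v\rangle|\ge1\}$. This event does not depend on $y$, and $\mu(R_i)\le16L^6\tau_i$. The event $T^{i+1}_y=T'\setminus R_i$ has measure at most $(\frac{13}{16}+\frac{16}L)\tau_i\le\tau_{i+1}$.

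After $O(L)$ steps, we have $\tau_i\le d^{-3}$. The union $R$ of the events $R_i$ has measure at most $160L^6\tau$, and all remaining $y$ satisfy $C(T_y)\preceq C(R)+O(L^{-5})I$. We let $V$ be the span of the eigenvectors counted in (8). ∎

We now return to the family $X$. We assume that $\mu$ is *isotropic*, by which we mean that $\mathbb Exx^\top=I$ and $\|x\|^2\le d$. Let $J=\lceil\log_2\sqrt d\,\rceil$. For $j=1,\dots,J$, we fix a decomposition from Lemma 6(ii) with $u=x$ and $\beta=d/2^j$, and we call its terms the *cells of level $j$*. The only cell of level $0$ is $\mu$ itself, which is $d$-regular by (3) and the bound $\|x\|^2\le d$.

A cell is *bad* for $T\subseteq X$ if it is exceptional or if $\mu_c(T)>\theta$. We call $T$ *thin* if $\mu(T)\le\theta$ and, for each $j\ge1$, the bad cells of level $j$ have total weight at most $L^{25}2^j/\sqrt d$.

**Lemma 12.** *If the sets $T_y$, $y\in Y$, are thin, then there is a subspace $W$ of dimension $\tilde O(\sqrt d)$ such that $\mathbb E[xx^\top\mathbf 1_{T_y}]\preceq O(1/L)$ on $W^\perp$ for all $y$ in a set of $\nu$-measure at least $\exp(-\tilde O(\sqrt d))$.*

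*Proof.* Enlarge the probability space by labels $c_0,\dots,c_J$, conditionally independent given $x$, so that $c_j=c$ has probability $p_c$ and the law of $x$ given $c_j=c$ is $\mu_c$. Let $T_y^j$ be the event that $x\in T_y$, that $c_j$ is not bad, and that $c_{j+1}$ is bad or $j=J$. These events cover $T_y$. Each $T_y^j$ has conditional probability $\tau_c\le\theta$ in every cell $c$ of level $j$, and
$$\Pr[T^j_y]\le\tilde O(2^j/\sqrt d).\tag{9}$$

Fix $j$. For a nonexceptional cell $c$ of level $j$ and for $\sigma=2^iL^{-4}\le2d$ with $i\ge1$, let $\Pi_c$ be the projection onto the eigenvectors of $\mathbb E_{\mu_c}xx^\top$ with eigenvalues in $(\sigma/2,\sigma]$. For the exceptional cell, put $\Pi_c=0$. Define
$$M_c=\Pi_c\,\mathbb E\big[xx^\top\mathbf 1_{T^j_y}\mid c_j=c\big]\,\Pi_c\preceq\sigma I.$$
We claim that we can make $\sum_cp_cM_c\preceq11L^{-4}$ on the complement of a subspace of dimension $\tilde O(\sqrt d)$, while keeping an $\exp(-\tilde O(\sqrt d))$ fraction of the current set of $y$.

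Sample $n=\lceil\sigma L^6\rceil$ cells $c(1),\dots,c(n)$ independently according to their weights. Note that $\sum_cp_c\sigma\Pi_c\preceq2I$. By (6) and Markov's inequality, the following hold for each $y$ with probability at least $1/2$:
$$\sum_cp_cM_c\preceq\frac2n\sum_iM_{c(i)}+L^{-4}I,\qquad\frac1n\sum_i\sigma\Pi_{c(i)}\preceq5I,\qquad\sum_i\tau_{c(i)}\le10n\Pr[T^j_y].$$
Fix a sample that works for half of the $y$.

In the cell $c$, the vector $u=\Pi_cx/\sqrt\sigma$ satisfies the assumptions of Lemma 11 with $\beta=\max(1,d/(2^j\sigma))$. Call an index $i$ *active* for $y$ if $\beta\tau_{c(i)}>L^{-7}$. There are no active indices if $\beta=1$. So, by (9), the sum of $\beta\tau_{c(i)}$ over the active indices is $\tilde O(\sqrt d)$. In particular, there are $\tilde O(\sqrt d)$ active indices.

By the pigeonhole principle, we may fix the active indices and the values $\tau_{c(i)}$ at these indices up to a factor of $2$. We then apply Lemma 11 to the active indices one after another, obtaining subspaces $V_i$. If $z$ is orthogonal to all $\Pi_{c(i)}V_i$, then
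$$z^\top M_{c(i)}z\le L^{-4}\sigma\|\Pi_{c(i)}z\|^2$$
for every $i$, active or not. The claim follows.

We apply the claim for all $j$ and $\sigma$, and we let $W$ be the sum of the resulting subspaces. In each cell, split $x$ into its $O(L)$ spectral components. The component with eigenvalues at most $L^{-4}$ contributes at most $L^{-4}$. The Cauchy–Schwarz inequality gives $\mathbb E[xx^\top\mathbf 1_{T_y^j}]\preceq O(L^{-2})$ on $W^\perp$, and we sum over $j$. ∎

### 4.3 Removing the large inner products

The following lemma is a sample compression statement. For $y\in\mathbb R^N$, put $T(y)=\{s\in[N]:|y_s|>1\}$.

**Lemma 13.** *Let $N$ be large, and let $E_0\subseteq E\subseteq\mathbb R^N$ be subspaces with $\dim E-\dim E_0\le k$. Let $\mathcal Y\subseteq E$ be a finite set such that*
$$\|z\mathbf 1_{T(y)}\|^2\le\|z\|^2/100\qquad\text{for all }z\in E_0\text{ and }y\in\mathcal Y.$$
*Put $M=2N^{\log_2N+3}$. Then every $y\in\mathcal Y$ has a set $R\subseteq[N]\setminus T(y)$ of size $O(k\ln^3N)$ with the following property: if $y'\in\mathcal Y$ and $T(y')\cap R=\emptyset$, then $|y'_s|\le M$ for all $s\notin T(y)$.*

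*Proof.* Restrict all vectors to the coordinates outside $T(y)$, keeping the names of the subspaces. The hypothesis remains true with $1/99$ in place of $1/100$. Let $U$ be the orthogonal complement of $E_0$ in $E$. Let $p_s$ be the projection of the $s$th unit vector onto $U$, and put $\ell(S)=\sum_{s\in S}\|p_s\|^2$. The total mass of $\ell$ is $\dim U\le k$, and $\|u\mathbf 1_S\|^2\le\ell(S)\|u\|^2$ for $u\in U$.

It suffices to find a set $R$ that meets $T(y')$ whenever the restricted vector $y'$ has norm greater than $M$. For such $y'$, put $v=y'/\|y'\|$ and $S_i=\{s:|v_s|\ge N^{-i}\}$. Then $S_i\subseteq T(y')$ for $i\le\log_2N+3$.

Write $v=z+u$ with $z\in E_0$ and $u\in U$. We have
$$\|z\|^2=\langle z,v\rangle\le(99^{-1/2}+N^{-1/2})\|z\|,\qquad\|u\|^2=\langle u,v\rangle\le\sqrt{\ell(S_1)}+N^{-1/2}.$$
The first inequality gives $\|u\|^2\ge0.98$, and then the second gives $\ell(S_1)>1/2$. As $\ell\le N$, there are an index $i\le\log_2N+2$ and a power of two $\lambda\ge1$ with
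$$\ell(S_i)\ge\lambda/2\qquad\text{and}\qquad\ell(S_{i+1})\le2\lambda.$$

Choose $s\in S_{i+1}$ with probability proportional to $\|p_s\|^2$, and apply (6) to the matrix $\ell(S_{i+1})\,p_sp_s^\top/\|p_s\|^2$. We find a subspace $U'$, spanned by $O(\lambda\ln N)$ of the vectors $p_s$, such that $\|u\mathbf 1_{S_{i+1}}\|^2\le\|u\|^2/99$ for all $u\in U$ orthogonal to $U'$. Hence $\|e\mathbf 1_{S_{i+1}}\|^2\le\frac2{99}\|e\|^2$ for all $e\in E$ orthogonal to $U'$.

Group the vectors $v$ according to $i$, $\lambda$, and $U'$. Subdivide the groups so that the projection of each group onto $U'$ has diameter at most $N^{-i-1}$. For a given $\lambda$, there are $\exp(O(\lambda\ln^3N))$ groups.

Let $g=v-v'$ for two vectors in the same group, and let $e$ be the component of $g$ orthogonal to $U'$. Outside the union of the two sets $S_{i+1}$, all entries of $g$ are at most $2N^{-i-1}$ in absolute value. Therefore
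$$\|e\|^2=\langle e,g\rangle\le\tfrac14\|e\|\|g\|+2N^{-i-1/2}\|e\|.$$
Since $\|g\|\le\|e\|+N^{-i-1}$, we get $\|g\|\le4N^{-i-1/2}\le N^{-i}/2$. Thus the set $S_i$ of any one member of a group is contained in $T(y')$ for every $y'$ in this group.

Now let $R$ consist of $O(k\ln^3N)$ coordinates chosen independently with probabilities proportional to $\ell$. Each of them hits a given set $S_i$ with probability at least $\lambda/(2k)$. By the union bound, some choice of $R$ hits the selected set of every group. ∎

**Corollary 14.** *Suppose that $\mu$ is isotropic and that the sets $T_y=\{x:|\langle x,y\rangle|>1\}$ are thin for all $y\in Y$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ with $\nu(Y')\ge\exp(-\tilde O(\sqrt d))$ such that $|\langle x,y\rangle|\le e^{L^3}$ on $X'\times Y'$ and*
$$\mu\big(X\setminus(X'\cup T_y)\big)\le d^{-10}\qquad\text{for every }y\in Y'.$$

*Proof.* Pass to the set of $y$ given by Lemma 12, and sample $N=d^{12}$ vectors $x_1,\dots,x_N$ from $\mu$. The empirical versions of $\mathbb Exx^\top$ and $\mathbb E[xx^\top\mathbf 1_{T_y}]$ have expected squared Frobenius error at most $d^2/N$.

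Let $X_y$ be the set of those $x$ that are combinations, with coefficients in $[-1,1]$, of at most $d$ sampled vectors outside $T_y$. Among $N+1$ samples, all vectors outside $T_y$ are such combinations of a maximum-volume basis chosen from them. By symmetry,
$$\mathbb E\,\mu\big(X\setminus(X_y\cup T_y)\big)\le d/(N+1).$$

So, after fixing the sample and discarding at most half of the $y$, we have $\mu(X\setminus(X_y\cup T_y))\le d^{-10}$, and both empirical errors are at most $1/d$. Lemma 13 then applies with $k=\tilde O(\sqrt d)$, where $E$, $E_0$, and $\mathcal Y$ are the images of the whole space, of $W^\perp$, and of the remaining $y$ under the map $z\mapsto(\langle x_s,z\rangle)_{s\in[N]}$.

There are $\exp(\tilde O(\sqrt d))$ possible sets $R$. Let $Y'$ consist of the $y$ with the most popular one, and put $X'=\bigcup_{y\in Y'}X_y$. For $y,y'\in Y'$ and $x\in X_y$, Lemma 13 gives $|\langle x,y'\rangle|\le dM\le e^{L^3}$. ∎

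### 4.4 The general case

Let $\mu_0$ and $\nu_0$ be the given measures, with $\gamma_0=z(\mu_0,\nu_0)\ge d^{-1/2}$. Put $\rho=\gamma_0/(\sqrt d\,L^C)$, where $C$ is a sufficiently large constant.

**Choosing the measures.** Write $s(\mu',\mu)=\ln\max(\mu'/\mu)$. Choose probability measures $\mu_1$ and $\nu$ that maximize
$$\ln z(\mu_1,\nu)-\rho\,s(\mu_1,\mu_0)-\rho\,s(\nu,\nu_0),$$
and put $\gamma=z(\mu_1,\nu)$. Then $\gamma\ge\gamma_0$ and
$$s(\mu_1,\mu_0)+s(\nu,\nu_0)\le L/\rho=\tilde O(\sqrt d/\gamma_0).\tag{10}$$
By maximality, all probability measures $\mu'$ and $\nu'$ satisfy
$$z(\mu',\nu')\le\gamma\exp\big(\rho\,s(\mu',\mu_1)+\rho\,s(\nu',\nu)\big).\tag{11}$$

We use the following theorem of Barthe [4]; see also Forster [9]. Let $\mu$ be a probability measure on finitely many nonzero vectors of a space $V$, and suppose that $\mu(V')<\dim V'/\dim V$ for every nonzero proper subspace $V'$. Then there is an invertible linear map $A$ of $V$ such that $Ax/\|Ax\|$ has second moment matrix $I/\dim V$.

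Given any measure, take a minimal subspace among those that maximize the ratio of measure to dimension. It carries at least a $1/d$ fraction of the mass, and the normalized restriction to it satisfies the above assumption. We remove such pieces from $\mu_1$ until mass at most $d^{-2}$ is left. One of the normalized pieces, call it $\mu$, satisfies
$$\mu\le d^3\mu_1\qquad\text{and}\qquad z(\mu,\nu)\ge(1-1/d)\gamma.$$
We replace $X$ by the support of $\mu$ and restrict each $y$, as a linear form, to the span of $X$. After a change of coordinates and a rescaling of each $x$, the measure $\mu$ is isotropic. These operations do not affect which inner products vanish. We fix cells of all levels as in Section 4.2.

**Choosing the scale of each $y$.** Call a nonexceptional cell $c$ *poor* for $y$ if
$$\mu_c(\langle x,y\rangle=0)<(1-\theta/10)\gamma,$$
and let $q_c$ be the $\nu$-measure of such $y$. If $c$ has level $j$, then $s(\mu_c,\mu_1)\le O(2^jL)$. We apply (11) to $\mu_c$ and to $\nu$ conditioned on $c$ not being poor. Since $(1-q_c)^{1-\rho}\le1-q_c+\rho$, we obtain
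$$z(\mu_c,\nu)\le\gamma\big(1-\theta q_c/10+O(\rho2^jL)\big).$$
Averaging over the cells of level $j$ gives $\sum_cp_cq_c\le O(L^{21}2^j/\sqrt d)$.

By Markov's inequality, there is a set $Y_1$ with $\nu(Y_1)\ge1/2$ such that, for all $y\in Y_1$ and all $j$, the poor cells of level $j$ have total weight at most $L^{24}2^j/\sqrt d$. In particular, the cell of level $0$ is not poor for these $y$.

For $y\in Y_1$, call a number $\tau>0$ *critical* if, at some level, the nonexceptional cells that are not poor and satisfy $\mu_c(|\langle x,y\rangle|\ge\tau)>\theta$ have total weight at least $1/d$.

If $y$ has a critical number, then it has a largest one, as $X$ is finite. We rescale $y$ so that this number is $1$, and we say that $y$ is of the *first type*. Otherwise, $y$ is of the *second type*, and we rescale it so that all its nonzero inner products exceed $e^{L^3}$ in absolute value. In both cases, $T_y=\{x:|\langle x,y\rangle|>1\}$ equals $\{x:|\langle x,y\rangle|\ge\tau\}$ for some noncritical $\tau$. Hence $T_y$ is thin.

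Let $X'$ and $Y'\subseteq Y_1$ be given by Corollary 14. Then $\mu(X')\ge1/2$. Every $y\in Y'$ of the second type is orthogonal to all of $X'$. If these $y$ carry at least half of the measure of $Y'$, then Theorem 2 follows from (10).

**Excluding the first type.** Suppose, to the contrary, that the vectors of the first type carry at least half of the measure of $Y'$. For $y\in Y'$, the cells of any one level with $\mu_c(X\setminus(X'\cup T_y))>d^{-2}$ have total weight at most $d^{-8}$. By averaging over levels and cells, we thus find a nonexceptional cell $c$ and a set $Y''\subseteq Y'$ with $\nu(Y'')\ge d^{-2}\nu(Y')$ such that, for every $y\in Y''$, the cell $c$ is not poor and
$$\mu_c(|\langle x,y\rangle|\ge1)>\theta,\qquad\mu_c\big(X\setminus(X'\cup T_y)\big)\le d^{-2}.$$

Let $\pi$ be the restriction of $\mu_c\times\nu(\cdot\mid Y'')$ to $X'\times Y''$. Its total mass is at most $1$, and
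$$\pi(\langle x,y\rangle=0)\ge(1-\theta/9)\gamma,\qquad\pi(|\langle x,y\rangle|<1)\le1-\theta.\tag{12}$$

Apply Lemma 9 to the normalization of $\pi$, with $\gamma/2$ in place of $\gamma$. This expresses $\pi$ as a nonnegative combination of $n_0\le\exp(\tilde O(\sqrt d/\gamma))$ product probability measures. The terms with coefficient at most $1/(n_0d)$ have total weight at most $1/d$. Every other term $\mu'\times\nu'$ satisfies
$$s(\mu',\mu_1)+s(\nu',\nu)\le\tilde O(\sqrt d/\gamma),$$
with implied constants that do not depend on $C$. So, if $C$ is large, (11) gives $z(\mu',\nu')\le(1+\theta/100)\gamma$.

Let $\alpha_1$ be the total weight of the terms with $|\langle x,y\rangle|<1$ on their support. Let $\alpha_2$ be the total weight of the other terms with $z(\mu',\nu')<\gamma/2$. Then $\alpha_1+\alpha_2\le1$, and $\alpha_1\le1-\theta$ by (12). Hence $\alpha_1+\alpha_2/2\le1-\theta/2$, and
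$$\pi(\langle x,y\rangle=0)\le\frac1d+\Big(1+\frac\theta{100}\Big)\Big(\alpha_1+\frac{\alpha_2}2+L^{-21}\Big)\gamma\le\Big(1-\frac\theta3\Big)\gamma.$$
This contradicts (12) and completes the proof of Theorem 2. ∎

## 5 Proofs of Corollaries 3 and 4

The upper bound in Corollary 3 follows from Theorem 2 if $\gamma\ge d^{-1/2}$, and from Lemma 8 otherwise. For the upper bound in Corollary 4, note that if there is no $K_{r,r}$, then the number $K$ from Theorem 2 exceeds $\ln(\min(m,n)/r)$.

For the constructions, let $d_0$ be the largest even integer with $d_0\le d-3$. Any two finite sequences $(x_i)$ and $(y_j)$ in $\mathbb R^{d_0}$, possibly with repetitions, give distinct points $(x_i,i,0,\dots,0)\in\mathbb R^d$ and distinct hyperplanes
$$\{t\in\mathbb R^d:\langle(t_1,\dots,t_{d_0}),y_j\rangle+j\,t_{d_0+2}+t_{d_0+3}=0\}.$$
Their incidences are exactly the pairs with $\langle x_i,y_j\rangle=0$.

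Let $x,y\in\mathbb Z^{d_0}$ have independent coordinates with a common symmetric distribution, whose probabilities are rational. Let $v$ be its variance and let $\alpha$ be its largest probability. Since $d_0$ is even, $\langle x,y\rangle$ has a nonnegative characteristic function, and so $0$ is its most likely value. Its variance is $d_0v^2$, and Chebyshev's inequality gives
$$\Pr[\langle x,y\rangle=0]\ge\frac{3}{4(1+4v\sqrt d)}.\tag{13}$$
On a subspace of codimension $j$, some $j$ coordinates are determined by the others, so such a subspace has probability at most $\alpha^j$. Therefore every complete bipartite subgraph has density at most $\alpha^{d_0}$.

Put $v_0=1/(16\gamma\sqrt d)$. For $\gamma\le1/2$ and $v\le v_0$, the right side of (13) is at least $\gamma$. If $v_0\le1$, let each coordinate be a random sign with a rational probability $p\in[v_0/4,v_0/2]$, and $0$ otherwise. If $v_0>1$, let it be uniform on the integers of absolute value at most $\sqrt{v_0}$. In both cases, $v\le v_0$ and $\ln(1/\alpha)\ge\Omega(\ln(1+v_0))$. This proves Corollary 3.

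For Corollary 4, we use the first distribution with a rational $p\le1/2$ slightly larger than $4\ln n/d_0$, and we sample $n$ vectors on each side. By (13), the expected density of incidences is some $\gamma\ge\Omega(\sqrt d/\ln n)$. So the density is at least $\gamma/2$ with probability at least $\gamma/2$.

A copy of $K_{2d,2d}$ gives $2d$ vectors on one side that lie in the span of $d_0/2$ of them. Every subspace of dimension at most $d_0/2$ has probability at most $n^{-2}$. Hence such a copy appears with probability at most $2n^{2d}n^{-3d}<\gamma/2$. This proves Corollary 4. ∎

**Remark.** Theorem 2 holds over every field of characteristic zero. The finitely many coordinates generate a field that embeds in $\mathbb C$. For a generic $\zeta\in\mathbb C$, the real bilinear form $\operatorname{Re}(\zeta\langle x,y\rangle)$ has the same zeros on $X\times Y$, and passing to it only doubles the dimension.

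We do not know whether the polylogarithmic factor can be removed, as Conjecture 1 predicts. Our bounds also do not narrow the gap between the known incidence exponents for fixed $d$.
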